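# Scaling limit of a reaction–diffusion particle system at a Hopf bifurcation

Claude

*Autonomous unpublished manuscript*

### Abstract

We consider finitely many species of particles on a two-dimensional discrete torus, which move by stirring and take part in slow reactions of finite range. Suppose that the associated rate equation undergoes a Hopf bifurcation. We show that the density field, seen in a rotating frame and after a shift of the bifurcation parameter, converges to the renormalised stochastic complex Ginzburg–Landau equation. The only symmetry required of the reactions is spatial reflection, the species may diffuse at different rates, and nothing is assumed about invariant measures.

The proof builds on the self-consistent renormalisation of local products due to Huang, Matetski and Weber [HMW25]. We combine it with a normal form for the generator, which removes quadratic terms that diverge in our scaling.

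**Contents.** 1 Introduction. 2 Semidiscrete equations from the particle system. 3 Solution of the complex Ginzburg–Landau equation. 4 Properties of discrete operators and kernels. 5 Renormalisation of the non-linearity. 6 The renormalised equation. 7 Lift of the martingales to Wick powers. 8 Proof of the main convergence result.

## 1 Introduction

The stochastic complex Ginzburg–Landau (CGL) equation describes a complex field $A(t,x)$ through

$$\partial_tA=d\Delta A+mA+\beta|A|^2A+\sqrt\Gamma\,\xi,\qquad A(0,\cdot)=A_0.\tag{1.1}$$Here $d,m,\beta\in\mathbb C$, $\operatorname{Re}d>0$, $\Gamma\ge0$, and $\xi$ is a complex space-time white noise. Without noise, (1.1) is the standard amplitude equation of a medium that begins to oscillate [Kur84, AK02]. With noise, it is the field theory proposed for the onset of synchronisation [RPJ04]. In two dimensions its solutions are distributions and the cubic term must be Wick ordered. Such solutions were constructed in [Tre19, Mat20], following [DPD03]; for three dimensions see [HIN17]. For general coefficients the equation is not a gradient flow, and no formula for its invariant measure is known.

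The physical role of (1.1) rests on the claim that it emerges from microscopic reactions. For example, spiral waves in lattice models of cyclic competition are analysed through a CGL equation obtained by formal expansions [RMF07, SMR13]. As far as we know, (1.1) has not been derived rigorously from a spatial particle system. The closest results are of three kinds.

- For stirring with slow reactions, the hydrodynamic limit is classical [DFL86, DN94]. Critical fluctuations were obtained recently at a pitchfork bifurcation in one dimension [DL25, CLT26]. There the non-Gaussian part of the limit is a single real variable.
- Non-linear stochastic PDEs have been derived from spin systems with Kac interactions [BPRS93, MW17, SW18, GMW25, Zha26, CY26]. These systems are reversible, the interaction acts through a local average, and the limits are gradient flows.
- At a Hopf bifurcation, critical fluctuations are known for mean-field spin models, which have no spatial variable [DPT19]. Stochastic amplitude equations have also been derived from other stochastic PDEs in one dimension [BHP05].

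In this article we derive (1.1) in two dimensions for general finite-range reactions. We start from an idea of [HMW25], where the KPZ equation is obtained from the weakly asymmetric exclusion process without using its invariant measure. There, renormalising a product of neighbouring spins reproduces the same product, and the resulting equation is solved by a Neumann series. We extend this mechanism to products of any degree.

### 1.1 Model and main convergence result

Let $\mathbb T_N=(\mathbb Z/N\mathbb Z)^2$ and $\varepsilon=1/N$. The system has finitely many *layers*. Layer $j$ has a finite state space $\Sigma_j$ and a stirring rate $D_j>0$. A configuration $\eta$ assigns a state $\eta_x^j\in\Sigma_j$ to each layer and site. The stirring generator $\mathcal S$ exchanges $\eta^j_x$ and $\eta^j_y$ at rate $D_j$, independently for each layer and each nearest-neighbour bond.

Fix a finite window $W=-W\subset\mathbb Z^2$ and rates $c(w,w')\ge0$, indexed by pairs of configurations on $W$ and invariant under the reflection $x\mapsto-x$. For each $x$, the reaction generator $\mathcal R$ replaces the configuration $w$ seen in $x+W$ by $w'$ at rate $c(w,w')$. The operator $\tilde{\mathcal R}$ is built in the same way from real reflection-invariant numbers $\tilde c$, with $c+t\tilde c\ge0$ for small $|t|$. We study the process with generator

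$$\mathcal L_N=\mathcal S+\varepsilon\mathcal R+\varepsilon^2\mu_N\tilde{\mathcal R}.\tag{1.2}$$

Remove one reference state from each $\Sigma_j$, and call the remaining states *species*. Let $\mathbf n_x$ be the column vector of the indicators of the species at $x$. Let $\mathbf E_\rho$ be the expectation under which all $\eta_x^j$ are independent and $\mathbf n_x$ has mean $\rho$. Define the polynomial vector fields

$$f(\rho)=\mathbf E_\rho[\mathcal R\mathbf n_0],\qquad\tilde f(\rho)=\mathbf E_\rho[\tilde{\mathcal R}\mathbf n_0].$$

Let $D$ be the diagonal matrix of the stirring rates of the species.

**Assumption 1** *There is a density $\rho_*$, giving positive mass to all states, with $f(\rho_*)=0$. All functions and derivatives below are evaluated at $\rho_*$, and $J=f'$.*

1. *$J$ has simple eigenvalues $\pm i\omega$ with $\omega>0$, and its other eigenvalues have negative real part. We fix a column $\mathbf r$ and a row $\mathbf l$ with $J\mathbf r=i\omega\mathbf r$, $\mathbf lJ=i\omega\mathbf l$ and $\mathbf l\mathbf r=1$.*
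2. *For each $\sigma>0$ all eigenvalues of $J-\sigma D$ have negative real part, and $d:=\mathbf lD\mathbf r$ has positive real part.*
3. *The number $\lambda:=\mathbf l\big[\tilde f'\mathbf r-f''(\mathbf r,J^{-1}\tilde f)\big]$ has non-zero real part.*

The second condition excludes instabilities at non-zero wave number. In the third, $\lambda$ is the velocity of the critical eigenvalue under the perturbation $\tilde f$.

The cubic coefficient of the limit is that of the classical Hopf normal form [Kuz04]:

$$\beta=\tfrac12\mathbf l\Big[f'''(\mathbf r,\mathbf r,\bar{\mathbf r})-2f''\big(\mathbf r,J^{-1}f''(\mathbf r,\bar{\mathbf r})\big)+f''\big(\bar{\mathbf r},(2i\omega-J)^{-1}f''(\mathbf r,\mathbf r)\big)\Big].\tag{1.3}$$

Let $\jmath(w,w')$ be the change of $\sum_{y\in W}\mathbf l\,\mathbf n_y$ in the reaction $w\to w'$, and set

$$\Gamma=\mathbf E_{\rho_*}\sum_{w'}c(\eta|_W,w')\,|\jmath(\eta|_W,w')|^2.\tag{1.4}$$

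With $\zeta_x=\mathbf n_x-\rho_*$, the rescaled amplitude is the distribution on $\mathbb T=(\mathbb R/\mathbb Z)^2$ given by

$$A_N(t)=N^{-3/2}e^{-i(\omega N+\nu_N)t}\sum_{x\in\mathbb T_N}\mathbf l\zeta_x(N^2t)\,\delta_{x/N}.\tag{1.5}$$

Fix a smooth even function $\hat\vartheta:\mathbb R^2\to[0,1]$ which equals $1$ for $|p|\le1$ and $0$ for $|p|\ge2$. For $r\ge1$ put $\vartheta_r(x)=N^{-2}\sum_p\hat\vartheta(rp)e^{ip\cdot x}$, where $p\in2\pi\varepsilon\mathbb Z^2$.

**Theorem 1.1** *Let Assumption 1 hold and let $\kappa>0$. There are real sequences $\mu_N^c,\nu_N=O(N^\kappa)$, depending only on the rates, $\rho_*$ and $\kappa$, with the following property.*

*Let $\mu\in\mathbb R$ and $\mu_N=\mu^c_N+\mu$. Take deterministic initial configurations such that $A_N(0)\to A_0$ as distributions and, for every $\alpha'>0$,*

$$\|\vartheta_r*\zeta(0)\|_\infty\le C_{\alpha'}(N/r)^{\alpha'}\big(N^{-1/2}+r^{-1}\big),\qquad1\le r\le N.\tag{1.6}$$

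*Let $A$ be the maximal renormalised solution of (1.1) on $\mathbb T$ with $m=\mu\lambda$, as defined in Section 3, and let $T_*$ be its explosion time. Then for each $T>0$ the processes can be coupled so that*

$$\mathbf 1_{T<T_*}\sup_{t\le T}\|A_N(t)-A(t)\|_{H^{-3}}\longrightarrow0\quad\text{in probability.}$$

**Remark 1.2** If $T_*=\infty$ almost surely, this gives convergence in law in $\mathcal D(\mathbb R_+,H^{-3})$. Global existence in the dissipative case $\operatorname{Re}\beta<0$ is the subject of [Tre19, Mat20]. We do not use it, so subcritical bifurcations are covered as well.

**Remark 1.3** By Hoeffding's inequality, (1.6) holds almost surely for independent states with means $\rho_*+2N^{-1/2}\operatorname{Re}(A_0(x/N)\mathbf r)$, where $A_0$ is continuous.

**Remark 1.4** An example is the stirred rock–paper–scissors model with mutation, a lattice version of the model of [SMR13]. There is one layer, and a site is empty or carries a type $s\in\mathbb Z/3\mathbb Z$. An individual reproduces onto each empty neighbour at rate $1/4$, kills each neighbour of the next type at rate $b/4$, and mutates to each other type at rate $b'$. Then

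$$f_s=\rho_s(1-\rho_1-\rho_2-\rho_3-b\rho_{s-1})+b'(\rho_{s-1}+\rho_{s+1}-2\rho_s).$$

At $\rho_s=1/(3+b)$ the eigenvalues are $-1$ and $\frac{b(1\pm i\sqrt3)}{2(3+b)}-3b'$. Take the mutations as $\tilde{\mathcal R}$. Assumption 1 then holds at $b'=b/(18+6b)$, with $\lambda=-3$.

**Remark 1.5** The constants $\mu_N^c$ and $\nu_N$ are defined by the finite construction leading to (5.5). We expect them to grow logarithmically, but we prove only the stated bound.

### 1.2 Methodology

In the scaling (1.5) the density differs from $\rho_*$ by about $N^{-1/2}$, while the reaction drift is $N^{3/2}$ times a local function. This function must therefore be evaluated with error $o(N^{-3/2})$. There are two obstacles.

1. *Local products.* Subtracting a total time derivative, as in the perturbed test function method [PSV77], turns a polynomial $u$ into a function of the smoothed density plus a new polynomial $\mathcal Ku$. The latter consists of reaction terms and of terms due to neighbouring particles. As in [HMW25], we regard this as an equation for $u$. If the smoothing time is slightly shorter than $N$, then $\mathcal K$ is small and we can use its Neumann series (Proposition 5.1). The linear terms produced along the way shift the critical point.

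2. *Oscillations.* After rescaling, the quadratic terms have size $N^{1/2}$. They are not resonant with the frequency $\omega$, but they change both the cubic and the linear coefficient. Fluctuations on the length scale $\sqrt N$ take part in this, so the normal form of the rate equation cannot be applied pointwise. We construct a normal form from the linearised reaction–diffusion semigroup instead (Lemma 5.2).

What remains is a regularised version of (1.1) driven by martingales, to which the method of [DPD03] applies. The stopping time and the continuation of the noise beyond it follow [MW17, HMW25].

### 1.3 Notation

We fix $T$, then a small $\theta<\kappa/6$, then $\delta>0$ much smaller than $\theta$. We set

$$r_0=N^{1/2-\delta},\qquad R=N^{(1+\theta)/2},\qquad t_0=N^{1-\delta},\qquad t_1=N^{1+2\theta}.$$

Constants $C$ in the exponents $C\delta$ and $C\theta$ are absolute. Other constants may depend on the model, on $T,\theta,\delta$ and on the degrees of polynomials, which are always bounded in $N$. We take $N$ large, and write $X\lesssim Y$ for $|X|\le N^{C\delta}Y$. Until they are chosen, $\mu_N$ and $\nu_N$ are any real numbers bounded by $N^{6\theta}$, and $\Omega=\varepsilon\omega+\varepsilon^2\nu_N$.

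A quantity is $O(N^{-\infty})$ if it decays faster than every power of $N$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-\infty})$.

We use three standard facts about martingales $M$ started at $0$.

- If $\langle M\rangle\le V^2$ and the jumps are at most $V$, then $\sup|M|\le N^{\delta/4}V$ w.o.p. (Freedman's inequality, see [SW86, App. B]).
- For $q\ge2$, the $L^q$ norm of $\sup|M|$ is at most $C_q$ times that of $\langle M\rangle^{1/2}+\sup|\Delta M|$ (the BDG inequality, see [GMW24, Prop. 2.1]).
- Vector martingales with uniformly vanishing jumps converge to a Brownian motion if their predictable covariations converge in probability to those of that Brownian motion [EK86, Thm. 7.1.4].

A *kernel* $k$ of degree $n$ is a complex function of $n$ pairs (species, site). We write $\|k\|$ for its $\ell^1$ norm, $\|k\|_2$ for its $\ell^2$ norm, and $\hat k$ for its Fourier transform in the sites. Thus $\hat k(0)$ is an $n$-linear form on density vectors. The kernel is *$r$-smooth* if $\hat k$ vanishes unless all momenta satisfy $|p_j|\le1/r$. It has *range* $\varrho$ if the entries involving a site at distance more than $\varrho$ from $0$ have total size $O(N^{-\infty})$. Kernels of degree one are viewed as row-vector valued functions.

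### 1.4 Structure of the article

Section 2 sets up the equation for the density, and Section 3 defines the limit. Section 4 collects kernel estimates, which Section 5 uses to construct the normal form. Section 6 derives a closed equation for the amplitude. Section 7 treats its noise, and Section 8 concludes the proof.

## 2 Semidiscrete equations from the particle system

### 2.1 Polynomials

Call a pair (layer, site) a *slot*. If $K$ is a set of pairs (species, site) lying in distinct slots, let $\zeta_K$ be the product of the corresponding components of $\zeta$. These monomials form a basis, so every function of $\eta$ is a polynomial $u=\sum_Ku(K)\zeta_K$. We write $u_x$ for its translate by $x$, and $\Pi_n,\Pi_{<n},\dots$ for the projections by degree. Its range is defined as for kernels.

Call $K$ *separated* if any two of its elements are at distance more than $\operatorname{diam}W$. Set

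$$\|u\|=\sum_K|u(K)|,\qquad\|u\|_c=\sum_{K\text{ not separated}}|u(K)|,\qquad\mathsf Eu(z)=\mathbf E_{\rho_*+z}[u].$$

Thus $|u|\le\|u\|$, and $\mathsf Eu$ is obtained by replacing each $\zeta_x$ by $z$. For a kernel $k$ let

$$I(k)=\sum k(a_1,\dots,a_n)\,\zeta_{a_1}\cdots\zeta_{a_n},$$

where the sum runs over tuples in distinct slots. Then $\|I(k)\|\le\|k\|$, and $I(k)$ depends only on the symmetrisation of $k$.

**Lemma 2.1** *We have $\|\mathcal Ru\|+\|\tilde{\mathcal R}u\|\le C\|u\|$ and $\mathsf E\mathcal Su=0$. Coefficientwise,*

$$\mathsf E\mathcal Ru=f(\rho_*+z)\cdot\nabla\mathsf Eu+O(\|u\|_c),$$

*and likewise for $\tilde{\mathcal R}$ and $\tilde f$. If $\Pi_{<n}u=0$, then $\|\Pi_{<n}\mathcal Ru\|\le C\|u\|_c$.*

*Proof.* Only boundedly many windows meet $K$. Stirring permutes monomials without changing their species. For separated $K$,

$$\mathcal R\zeta_K=\sum_{a\in K}(\mathcal R\zeta_a)\,\zeta_{K\setminus\{a\}},\tag{2.1}$$

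and the two factors depend on disjoint sets of sites. The same holds for $\tilde{\mathcal R}$. Finally, $\mathsf E\mathcal R\zeta_0=f(\rho_*+z)$ has no constant term. □

### 2.2 The mild equation

By reflection symmetry,

$$\mathcal R\zeta_0=J\zeta_0+B+U,\qquad B=\sum_yB_y(\zeta_y+\zeta_{-y}-2\zeta_0).\tag{2.2}$$

Here the $B_y$ are finitely many matrices, and $U$ is a vector of local polynomials with $\Pi_{<2}U=0$. Put

$$F=B+U+\varepsilon\mu_N\tilde{\mathcal R}\zeta_0-i\varepsilon\nu_N\zeta_0.$$

For a kernel $\phi$ of degree one, let $\mathcal A\phi=(\Delta\phi)D+\varepsilon\phi J$, with the lattice Laplacian. Let $Q_s=e^{s\mathcal A}$ and $\phi_s=e^{i\varepsilon^2\nu_Ns}Q_s\phi$. For $t'\le t$, Dynkin's formula gives

$$I(\phi)(t)=I(\phi_{t-t'})(t')+\varepsilon\int_{t'}^t\sum_x\phi_{t-s}(x)F_x(s)\,ds+\int_{t'}^t\sum_x\phi_{t-s}(x)\,dM_x(s),\tag{2.3}$$

where $M_x$ is the martingale part of $\zeta_x$. The last term has jumps at most $C\sup_s\|\phi_s\|_\infty$. Its bracket is at most

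$$C\int_0^{t-t'}\big(\|\nabla\phi_s\|_2^2+\varepsilon\|\phi_s\|_2^2\big)\,ds.\tag{2.4}$$

We work with the smoothed amplitude $a=\vartheta_R*\mathbf l\zeta$, extended off the lattice as a trigonometric polynomial. Its rescaled version is

$$\mathsf A_N(t,X)=N^{1/2}e^{-i\Omega N^2t}a(N^2t,NX),\qquad X\in\mathbb T.$$

A trigonometric polynomial with momenta $|p|\le1$ equals its lattice convolution with $\vartheta_1$. Its supremum is therefore at most $C$ times its maximum on $\mathbb T_N$.

### 2.3 A priori bounds

Call $\eta$ *good* if

$$\|\vartheta_r*\zeta\|_\infty\le N^\delta/r\qquad\text{for all dyadic }r\in[1,\sqrt N].\tag{2.5}$$

One transition changes the left side by $O(r^{-2})$. Let $\tau_N$ be the first time at which $\eta$ is not good or $\|a\|_\infty>N^{-1/2+\delta/2}$, capped at $TN^2$. By (1.6), both bounds hold at time $0$ with $\delta/4$ in place of $\delta$ and $\delta/2$.

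Let $|u|_{\rm g}$ be the supremum of $|u|$ over configurations that are good or one transition away from a good one. Let $\operatorname{osc}_bu$ and $\operatorname{osc}_xu$ be the largest changes of $u$, starting from a good configuration, under an exchange at the bond $b$ and a reaction in $x+W$ respectively. Set

$$[u]=\sum_b\operatorname{osc}_bu+\sqrt\varepsilon\sum_x\operatorname{osc}_xu,\qquad|\!|\!|u|\!|\!|=\varepsilon\|u\|+\|u\|_c+|u|_{\rm g}+[u].$$

Clearly $|\!|\!|u|\!|\!|\le C\|u\|$.

Let $\mathcal M_x$ be the compensated sum of $\jmath$ over the reactions in $x+W$. Take independent complex Brownian motions $\mathsf B_x$ with $\mathbb E|\mathsf B_x(t)|^2=t$, and define

$$\mathsf M_x(t)=N^{-3/2}\int_0^{N^2t\wedge\tau_N}e^{-i\Omega s}d\mathcal M_x(s)+\varepsilon\sqrt\Gamma\big(\mathsf B_x(t)-\mathsf B_x(t\wedge\varepsilon^2\tau_N)\big).$$

These martingales are orthogonal, have no common jumps, and have brackets growing at rate at most $CN^{-2}$. Finally, let

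$$g_s(x)=N^{-2}\sum_p\hat\vartheta(Rp)e^{-sd|p|^2+ip\cdot x},\qquad\mathsf g_s(X)=N^2g_{N^2s}(NX),$$

$$Z_N(t,X)=\sum_x\int_0^t\mathsf g_{t-s}(X-x/N)\,d\mathsf M_x(s).\tag{2.6}$$

The jumps of $Z_N$ and $\mathsf A_N$ are $O(N^{-1/2})$.

## 3 Solution of the complex Ginzburg–Landau equation

Let $\mathcal C^s$ be the closure of the smooth functions in $B^s_{\infty,\infty}(\mathbb T)$, and let $P_t=e^{td\Delta}$. Fix $\alpha=1/100$ and $q=1000$, and put $\mathcal Y=L^q([0,T],\mathcal C^{-\alpha})^4$. For $\mathbf Y\in\mathcal Y$ consider

$$v(t)=P_tA_0+\int_0^tP_{t-s}\Big\{m(v+Y_1)+\beta\big(|v|^2v+2|v|^2Y_1+v^2\bar Y_1+2vY_2+\bar vY_3+Y_4\big)\Big\}ds.\tag{3.1}$$

For a function $Z$ and a number $\mathfrak c$ let

$$\mathbf Y(Z,\mathfrak c)=\big(Z,\ |Z|^2-\mathfrak c,\ Z^2,\ (|Z|^2-2\mathfrak c)Z\big).$$

With this choice and $A=Z+v$, the expression in braces equals $mA+\beta(|A|^2-2\mathfrak c)A$.

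**Proposition 3.1** *For $(A_0,\mathbf Y,m,\beta)\in\mathcal C^{-\alpha}\times\mathcal Y\times\mathbb C^2$, equation (3.1) has a unique maximal solution with $t^{3\alpha/2}\|v(t)\|_{\mathcal C^{2\alpha}}$ locally bounded. The set of data for which it exists on $[0,T]$ is open. On this set, $v-P_\bullet A_0\in C([0,T],\mathcal C^{2\alpha})$ depends continuously on the data.*

*Proof.* We have $\|P_tu\|_{\mathcal C^{2\alpha}}\le Ct^{-3\alpha/2}\|u\|_{\mathcal C^{-\alpha}}$, and multiplication is continuous from $\mathcal C^{2\alpha}\times\mathcal C^{-\alpha}$ to $\mathcal C^{-\alpha}$ [BCD11, Ch. 2]. By Hölder's inequality,

$$\int_0^t(t-s)^{-3\alpha/2}s^{-9\alpha/2}y(s)\,ds\le Ct^{1-1/q-6\alpha}\|y\|_{L^q}.$$

For a time depending only on the size of the data, the right side of (3.1) is therefore a contraction on a ball of the weighted norm. The integral term is locally Lipschitz in $v$ and the data, with values in $C([0,t],\mathcal C^{2\alpha})$. Restarting gives the maximal solution. If it exists on $[0,T]$, finitely many restarts give the last two claims. □

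Let $Z(t)=\sqrt\Gamma\int_0^tP_{t-s}\xi(ds)$, where $\mathbb E[\xi\bar\xi]$ is the Dirac mass and $\mathbb E[\xi\xi]=0$. Let $Z^{(h)}$ be its image under the Fourier multiplier $\hat\vartheta(h\,\cdot)$, and set

$$\mathfrak c^{(h)}=\frac{\Gamma}{2\operatorname{Re}d}\sum_{p\in2\pi\mathbb Z^2\setminus\{0\}}\frac{\hat\vartheta(hp)^2}{|p|^2},\qquad\mathfrak c_N=\mathfrak c^{(R/N)}=O(\log N).$$

By the standard construction of Wick powers [DPD03, Tre19, Mat20], $\mathbf Y(Z^{(h)},\mathfrak c^{(h)})$ converges in probability in $\mathcal Y$ to some $\mathbf Y_\infty$ as $h\to0$. The renormalised solution of (1.1) is $A=Z+v$, where $v$ solves (3.1) with $\mathbf Y=\mathbf Y_\infty$.

## 4 Properties of discrete operators and kernels

### 4.1 The linearised semigroup

The symbol of $Q_s$ is $\exp(\varepsilon s(J-\sigma D))$, where

$$\sigma=N(4-2\cos p_1-2\cos p_2)\asymp N|p|^2.$$

For small $\sigma$, perturbation of simple eigenvalues gives

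$$e^{t(J-\sigma D)}=\sum_\pm e^{t\Lambda_\pm(\sigma)}\pi_\pm(\sigma)+O(e^{-ct}),\tag{4.1}$$

$$\Lambda_+=\overline{\Lambda_-}=i\omega-d\sigma+O(\sigma^2),\qquad\pi_+=\overline{\pi_-}=\mathbf r\mathbf l+O(\sigma).$$

Moreover,

$$\|e^{t(J-\sigma D)}\|\le Ce^{-c\sigma t}\qquad\text{for all }t,\sigma\ge0.\tag{4.2}$$

For small $\sigma$ this follows from (4.1), and for large $\sigma$ from the positivity of $D$. In between it follows from Assumption 1(2) and compactness.

We also record a consequence of the Cauchy–Schwarz inequality and Parseval's identity. Let $k$ have degree at most three and range $\lesssim\varrho$, where $\varrho\le CN$. Suppose that $\hat k=O(N^{-\infty})$ unless all $|p_j|\lesssim1/\varrho$. Then

$$\|k\|\lesssim\sup|\hat k|+O(N^{-\infty}).\tag{4.3}$$

**Lemma 4.1** *Let $0\le s\le TN^2$, and let $y$ be a real unit row vector.*

*(a) For $1\le r\le R$ and all $j,n\ge0$,*

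$$|\nabla^jQ_s(\vartheta_ry)(x)|\le C(r^2+s)^{-1-j/2}\big(1+|x|/\sqrt{r^2+s}\big)^{-n}.$$

*The same holds for $Q_s(\mathbf 1_{\{0\}}y)$ with $r=1$, and for $g_s$ at real $x$ with $r=R$. In particular, $Q_s$ is uniformly bounded on $\ell^1$ and increases ranges by at most $N^\delta\sqrt{1+s}$.*

*(b) The difference $\mathcal E_s=Q_s(\vartheta_R\mathbf l)-e^{i\varepsilon\omega s}g_s\mathbf l$ satisfies*

$$\|\mathcal E_s\|\lesssim\frac N{R^2+s},\qquad\|\mathcal E_s\|_2^2\lesssim\frac{N^2}{(R^2+s)^3},\qquad\|\partial_s\mathcal E_s\|\lesssim\frac1{R^2+s}.$$

*(c) For $1\le r\le\sqrt N$,*

$$Q_{t_1}(\vartheta_ry)=2\operatorname{Re}\big(e^{i\varepsilon\omega t_1}(y\mathbf r)g_{t_1}\mathbf l\big)+\mathcal E'+O(N^{-\infty}),$$

*where $\mathcal E'$ is $R$-smooth and $\|\mathcal E'\|\lesssim N^{-2\theta}$.*

*Proof.* By Duhamel's formula, each derivative in $\sigma$ costs a factor $Ct$ in (4.2). So the $n$-th derivatives in $p$ of the symbols in (a) are bounded by $C(r^2+s)^{(n-j)/2}e^{-c(r^2+s)|p|^2}$. Integration by parts gives (a) on $\mathbb Z^2$, and periodisation gives it on $\mathbb T_N$.

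For (b), note that $\mathbf l(1-\pi_+(\sigma))=O(\sigma)$ and

$$\varepsilon s\Lambda_+(\sigma)=i\varepsilon\omega s-sd|p|^2+O(sN|p|^4).$$

Hence $|\hat{\mathcal E}_s(p)|\le CN|p|^2e^{-cs|p|^2}\mathbf 1_{|p|\le2/R}$. The first two bounds follow from (4.3) and Parseval's identity. For the third, write

$$\partial_s\mathcal E_s=\mathcal A\mathcal E_s+e^{i\varepsilon\omega s}\big((\Delta g_s)\mathbf lD-(\partial_sg_s)\mathbf l\big),$$

and use that $\mathcal A$ has norm $O(\varepsilon)$ on $\sqrt N$-smooth functions.

In (c), all symbols are $O(N^{-\infty})$ for $|p|\ge N^\delta t_1^{-1/2}$. For smaller $p$, their difference is $\lesssim N/t_1$ by (4.1). Convolve the difference with $\vartheta_{2R}$ and apply (4.3). □

### 4.2 Smooth kernels

**Lemma 4.2** *Let $k$ be an $r$-smooth kernel of degree $n$, with $1\le r\le\sqrt N$. Then*

$$|I(k)|_{\rm g}+[I(k)]\le C\|k\|\min(1,N^\delta/r)^n,\qquad\|I(k)\|_c\le Cr^{-2}\|k\|.$$

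*Proof.* We may take $r$ dyadic. Since $k=k*\vartheta_r^{\otimes n}$, it suffices to treat $k=\phi_1\otimes\dots\otimes\phi_n$, where each $\phi_j$ is a translate of $\vartheta_r$ carried by one species. The second bound then follows from $\|\vartheta_r\|_\infty\le Cr^{-2}$.

By inclusion–exclusion, $I(k)$ is a linear combination, over partitions of $\{1,\dots,n\}$, of products over the blocks $P$ of

$$S_P=\sum_x\prod_{j\in P}\phi_j(x)\zeta_x.$$

For a singleton, (2.5) gives $|S_P|_{\rm g}\le C\min(1,N^\delta/r)$. For larger blocks, $|S_P|\le Cr^{-2(|P|-1)}\le Cr^{-|P|}$. An exchange changes $S_P$ by at most a constant times the gradient of $\prod_{j\in P}\phi_j$. Thus, for every block,

$$[S_P]\le C(r^{-1}+\sqrt\varepsilon)\,r^{-2(|P|-1)}\le Cr^{-|P|}.$$

The product rule for differences finishes the proof. □

### 4.3 The stirring semigroup

Regard the $n$ variables of a kernel as particles with fixed species. Let $\mathcal S^{\rm st}$ be the generator that stirs them within their layers. Let $\mathcal S^{\rm ind}$ be the generator of independent walks with the same jump rates. By symmetry, $\mathcal SI(k)=I(\mathcal S^{\rm st}k)$. On tuples in distinct slots,

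$$(\mathcal S^{\rm st}-\mathcal S^{\rm ind})k=\sum D_j\big[k(x,y)+k(y,x)-k(x,x)-k(y,y)\big].\tag{4.4}$$

The sum runs over pairs of particles in a common layer $j$ at neighbouring sites $x,y$, with the other variables frozen. For $k=\phi\otimes\psi$ the summand is $-D_j\nabla\phi\nabla\psi$. This is the counterpart of the kernel $\nabla^-G\,\nabla^+G$ in [HMW25].

Let $\mathcal P_t=e^{t\mathcal S}$. Let $p_t^K$ be the law at time $t$ of independent walks started from $K$, viewed as a kernel. The following comparison is of a classical type [Lig05, Ch. VIII], [DP91].

**Lemma 4.3** *For $t\le N^2$,*

$$\|\mathcal P_t\zeta_K\|\le1,\qquad\|\mathcal P_t\zeta_K\|_c\le\frac C{1+t},\qquad\|\mathcal P_t\zeta_K-I(p_t^K)\|\le\frac{C\log(2+t)}{1+t}.$$

*Proof.* The polynomial $\mathcal P_t\zeta_K$ is $I$ of the law of the stirred particles $X_t$, which gives the first bound. For any bounded function $h$, Duhamel's formula reads

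$$\mathbb E^{\rm st}h(X_t)-\mathbb E^{\rm ind}h(X_t)=\int_0^t\mathbb E^{\rm st}\big[(\mathcal S^{\rm st}-\mathcal S^{\rm ind})e^{(t-s)\mathcal S^{\rm ind}}h(X_s)\big]ds.\tag{4.5}$$

Take two particles in one layer and $h=\sum_z\phi_z\otimes\phi_z$, where the $\phi_z$ are the indicators of all translates of a fixed square. The integrand is non-positive by (4.4). So the probability that the two particles are within a fixed distance is at most $C/(1+t)$, as for independent walks. Particles in different layers are independent. This proves the second bound.

For general $|h|\le1$, the mixed differences in (4.5) are at most $C/(1+t-s)$. The total variation distance between the two laws is therefore at most

$$C\int_0^t(1+s)^{-1}(1+t-s)^{-1}ds,$$

which gives the third bound. □

Put $\mathcal D=\mathcal S+\varepsilon\mathcal R-i\varepsilon\omega$. Let $\mathcal A^{(n)}$ be the sum of copies of $\mathcal A$ acting on each variable of a kernel of degree $n$.

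**Lemma 4.4** *If $k$ is $r_0$-smooth of degree $n\ge2$, then*

$$\mathcal DI(k)=I\big((\mathcal A^{(n)}-i\varepsilon\omega)k\big)+\mathcal N(k),\qquad\|\mathcal N(k)\|\lesssim\varepsilon\|k\|,\quad\|\Pi_{\le n}\mathcal N(k)\|\lesssim\varepsilon^2\|k\|.$$

*Proof.* Write $k=k*\vartheta_{r_0}^{\otimes n}$. In $\ell^1$, each discrete derivative gains a factor $r_0^{-1}$. Restricting two particles to a bounded distance gains $r_0^{-2}\lesssim\varepsilon$. So (4.4) has norm $\lesssim\varepsilon^2\|k\|$.

In $\varepsilon\mathcal RI(k)$ we may discard or restore tuples with two nearby particles at the same cost. For the other tuples use (2.1) and (2.2). The term $J\zeta$ completes $\mathcal A^{(n)}$. The term $B$ gives $\varepsilon$ times second differences of $k$. The term $U$ gives a polynomial of norm at most $C\varepsilon\|k\|$, all of whose terms have degree greater than $n$. □

## 5 Renormalisation of the non-linearity

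This section is deterministic. Its constructions do not involve $\mu_N$ or $\nu_N$.

### 5.1 The Neumann series

**Proposition 5.1** *Let $u$ be homogeneous of degree $n\ge2$. Then*

$$u=-\mathcal D\Psi+\sum_{j\ge2}I(k_j)+\ell+u^{\rm err}.\tag{5.1}$$

*Here the sum has boundedly many terms, $k_j$ is an $r_0$-smooth kernel of degree $j$, $\ell$ is affine, and $\Pi_{<2}\Psi=0$. Moreover,*

$$|\!|\!|\Psi|\!|\!|+\sum_j\|k_j\|\lesssim\|u\|,\qquad\|\ell\|+\sum_{j<n}\|k_j\|\lesssim\varepsilon\|u\|,\qquad\|u^{\rm err}\|\le N^{-10}\|u\|.$$

*If $\|u\|\le N$, all ranges exceed that of $u$ by at most $N^{1/2+\delta}$.*

*Proof.* For any $v$ with $\Pi_{<2}v=0$ put $\Psi_v=\int_0^{t_0}\mathcal P_tv\,dt$. By Lemma 4.3,

$$\|\Psi_v\|\le t_0\|v\|,\qquad\|\Psi_v\|_c\le C\log N\,\|v\|.$$

For $N^{2\delta}\le t\le t_0$, the kernel $p_t^K$ differs by $O(N^{-\infty})$ from an $N^{-\delta}\sqrt t$-smooth one. Lemmas 4.2 and 4.3 then give $|\mathcal P_tv|_{\rm g}+[\mathcal P_tv]\lesssim\|v\|/t$. For smaller $t$ we use the bound $C\|v\|$. Altogether $|\!|\!|\Psi_v|\!|\!|\lesssim\|v\|$.

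Define

$$\mathcal Tv=\sum_Kv(K)\,I\big(p_{t_0}^K*\vartheta_{2r_0}^{\otimes|K|}\big).$$

Its kernels are $r_0$-smooth. The cutoff changes them only by $O(N^{-\infty})\|v\|$, because $t_0/r_0^2=N^\delta$. Since $\mathcal S\Psi_v=\mathcal P_{t_0}v-v$, we have

$$v=-\mathcal D\Psi_v+\mathcal Tv+\mathcal Kv,\qquad\mathcal Kv:=\varepsilon(\mathcal R-i\omega)\Psi_v+(\mathcal P_{t_0}-\mathcal T)v.\tag{5.2}$$

Only $\mathcal R$ changes the degree. Lemmas 2.1 and 4.3 therefore give, for each $j$,

$$\|\mathcal Kv\|\le CN^{-\delta}\|v\|,\qquad\|\Pi_{<j}\mathcal Kv\|\le CN^{-\delta}\|\Pi_{<j}v\|+C\varepsilon\log N\,\|v\|.$$

Let $v_0=u$ and $v_{s+1}=\Pi_{\ge2}\mathcal Kv_s$. Sum (5.2) over $0\le s<s_*:=\lceil11/\delta\rceil$. This gives (5.1) with

$$\Psi=\sum_s\Psi_{v_s},\qquad\sum_jI(k_j)=\sum_s\mathcal Tv_s,\qquad\ell=\sum_s\Pi_{<2}\mathcal Kv_s,\qquad u^{\rm err}=v_{s_*}.$$

By induction, $\|v_s\|\le C_sN^{-s\delta}\|u\|$ and $\|\Pi_{<n}v_s\|\le C_s\varepsilon\log N\,\|u\|$, and the bounds follow. Each step increases the range by at most $CN^\delta\sqrt{t_0}$. □

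### 5.2 Non-resonant terms

**Lemma 5.2** *Let $k$ be a symmetric $r_0$-smooth kernel of degree $n$ with $\|k\|\lesssim1$. Suppose that either*

1. *$n=2$ and $L=N^{1+\delta}$, or*
2. *$n=3$, $L=N^{1+4\theta}$, $k$ has range $\lesssim R$, and $\hat k(0)(\mathbf r,\mathbf r,\bar{\mathbf r})=0$.*

*Then $I(k)=-\mathcal D\Psi+u'+I(k^\sharp)$, where $\Psi$ is homogeneous of degree $n$ and*

$$|\!|\!|\Psi|\!|\!|+\|u'\|\lesssim\varepsilon L,\qquad\|\Pi_{\le n}u'\|\lesssim\varepsilon^2L.$$

*The kernel $k^\sharp$ is $r_0$-smooth. Its norm is $O(N^{-\infty})$ in case 1 and $\lesssim N^{-3\theta/2}$ in case 2. Ranges increase by $\lesssim\sqrt L$.*

*Proof.* Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $k_s=e^{-i\varepsilon\omega s}Q_s^{\otimes n}k$, set

$$\Psi=\int_0^\infty\chi(s/L)I(k_s)\,ds,\quad u'=\int_0^\infty\chi(s/L)\mathcal N(k_s)\,ds,\quad k^\sharp=-\frac1L\int_0^\infty\chi'(s/L)k_s\,ds.$$

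The identity follows from Lemma 4.4 and integration by parts. The bounds on $\Psi$, $u'$ and the ranges follow from Lemmas 4.1(a), 4.2 and 4.4.

By (4.2), $\hat k^\sharp=O(N^{-\infty})$ unless all $|p_j|\le N^{\delta/4}L^{-1/2}$. For such momenta $\sigma_j\to0$, and we insert (4.1) in each variable. Terms containing a factor $O(e^{-c\varepsilon s})$ are $O(N^{-\infty})$. Every other term corresponds to a choice of $n$ signs. It is $\hat k$, composed with the projections $\pi_\pm(\sigma_j)$, times

$$\int_1^2\chi'(t)e^{\varepsilon Lt\Theta}dt,\qquad\Theta=\sum_j\Lambda_\pm(\sigma_j)-i\omega.$$

Here $\operatorname{Re}\Theta\le0$. Also $|\Theta|\ge\omega/2$, unless $n=3$ and exactly two signs are positive. Outside this exceptional case, repeated integration by parts shows that the integral is $O(N^{-\infty})$. This settles case 1.

In the exceptional case, the composition of $\hat k(0)$ with the projections $\pi_\pm(0)$ vanishes, by assumption and symmetry. Replacing the momenta by $0$ costs

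$$\lesssim R/\sqrt L+N/L\lesssim N^{-3\theta/2}.$$

We conclude by (4.3) with $\varrho=\sqrt L$. □

### 5.3 The normal form and the renormalisation constants

Let $\varphi=\vartheta_R\mathbf l$ and $\mathcal W=I(\varphi\otimes\varphi\otimes\bar\varphi)$. Restoring the diagonal terms shows that

$$\mathcal W_x=|a(x)|^2a(x)+O\big(R^{-2}|a(x)|+R^{-4}\big).\tag{5.3}$$

Call a polynomial *removable* if it has the form $-\mathcal D\Psi+\ell+u^{\rm err}$, where $\Pi_{<2}\Psi=0$, $\ell$ is affine, both have range $N^{1/2+3\theta}$, and

$$|\!|\!|\Psi|\!|\!|+N\|\ell\|\le CN^{5\theta},\qquad|u^{\rm err}|_{\rm g}\le CN^{-3/2-\theta},\qquad\|\Pi_{\le3}u^{\rm err}\|\le CN^{-\theta}.$$

**Proposition 5.3** *There is a number $\beta_N\lesssim1$ such that $\mathbf lU-\beta_N\mathcal W$ is removable. We write*

$$\mathbf lU=\beta_N\mathcal W-\mathcal D\Psi+\ell+u^{\rm err}.\tag{5.4}$$

*Proof.* Write $\equiv$ for equality up to removable terms. All ranges below are $\lesssim N^{1/2+2\theta}$.

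Let $k$ be $r_0$-smooth. Suppose that it has degree at least four and norm $\lesssim N^{4\theta}$, or degree two or three and norm $\lesssim\varepsilon N^{4\theta}$. Lemma 4.2 gives $|I(k)|_{\rm g}\lesssim N^{-2+4\theta}$, so $I(k)\equiv0$. We use this after each application of Proposition 5.1, which we apply to every homogeneous part of degree at least two.

First, Proposition 5.1 gives $\mathbf lU\equiv I(k_2)+I(k_3)$. Case 1 of Lemma 5.2 gives $I(k_2)\equiv u'$, with $\|u'\|\lesssim1$ and $\|\Pi_{\le2}u'\|\lesssim\varepsilon$. A second application of Proposition 5.1 gives $u'\equiv I(k_3')$. The cubic kernels $k_3$ and $k_3'$ have norm $\lesssim1$ and range $\lesssim\sqrt N$.

Let $k$ be the symmetrisation of $k_3+k_3'-\beta_N\,\varphi\otimes\varphi\otimes\bar\varphi$. Since $\mathbf l\mathbf r=1$ and $\mathbf l\bar{\mathbf r}=0$, there is a unique $\beta_N\lesssim1$ with $\hat k(0)(\mathbf r,\mathbf r,\bar{\mathbf r})=0$. Case 2 of Lemma 5.2 gives

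$$I(k)\equiv u''+I(k^\sharp),\qquad\|u''\|\lesssim N^{4\theta},\quad\|\Pi_{\le3}u''\|\lesssim\varepsilon N^{4\theta}.$$

A third application of Proposition 5.1 gives $u''\equiv0$. Finally, $\|k^\sharp\|\lesssim N^{-3\theta/2}$ and $|I(k^\sharp)|_{\rm g}\lesssim N^{-3/2-3\theta/2}$, so $I(k^\sharp)\equiv0$. □

For a polynomial $u$ let $\operatorname{res}u=\nabla\mathsf Eu(0)\cdot\mathbf r$. With $\Psi$ from (5.4), put

$$\tilde u=\mathbf l\tilde{\mathcal R}\zeta_0+\varepsilon\tilde{\mathcal R}\Psi,\qquad\lambda_N=\operatorname{res}\tilde u.$$

Note that $\|\tilde u\|\le CN^{5\theta}$.

**Lemma 5.4** *We have $\beta_N\to\beta$ and $\lambda_N\to\lambda$.*

*Proof.* Let $h=\varepsilon\mathsf E\Psi$. It has no terms of degree below two, and we write its quadratic part as $\frac12H_N(z,z)$. Apply $\mathsf E$ to (5.4), and use Lemma 2.1 together with $\varepsilon\|\Psi\|_c\to0$. In degrees two and three we obtain

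$$\mathbf lf(\rho_*+z)=\beta_N(\mathbf lz)^2(\bar{\mathbf l}z)+\big(i\omega-f(\rho_*+z)\cdot\nabla\big)h+o(1).$$

In degree two this reads

$$i\omega H_N(y,y')-H_N(Jy,y')-H_N(y,Jy')=\mathbf lf''(y,y')+o(1).$$

No sum of two eigenvalues of $J$ equals $i\omega$. So $H_N$ converges to a form $H$, which satisfies

$$H(\mathbf r,y)=-\mathbf lf''(\mathbf r,J^{-1}y),\qquad H(\bar{\mathbf r},y)=\mathbf lf''\big(\bar{\mathbf r},(2i\omega-J)^{-1}y\big).$$

In degree three, put $z=b\mathbf r+\bar b\bar{\mathbf r}$ and take the coefficient of $b^2\bar b$. On this plane $Jz\cdot\nabla=i\omega(b\partial_b-\bar b\partial_{\bar b})$, so the cubic part of $h$ drops out exactly. Hence

$$\beta_N\to\tfrac12\mathbf lf'''(\mathbf r,\mathbf r,\bar{\mathbf r})+H\big(\mathbf r,f''(\mathbf r,\bar{\mathbf r})\big)+\tfrac12H\big(\bar{\mathbf r},f''(\mathbf r,\mathbf r)\big),$$

which is (1.3). Lemma 2.1 also gives $\lambda_N=\mathbf l\tilde f'\mathbf r+H_N(\mathbf r,\tilde f)+o(1)\to\lambda$. □

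Since $\operatorname{Re}\lambda\ne0$, we can now define real numbers $\mu_N^c$ and $\nu_N$ by

$$N\operatorname{res}\ell+\mu_N^c\lambda_N-i\nu_N=-2\beta_N\mathfrak c_N,\tag{5.5}$$

with $\ell$ from (5.4). They are $O(N^{5\theta})$, as required.

## 6 The renormalised equation

### 6.1 Bounds on time integrals

Fix $t\le TN^2$. Let $G_s(x)$ be a deterministic scalar function, which is $C^1$ in $s$ on a subinterval of $[0,t]$ and zero outside it. Set

$$\mathcal J(G,u)=\varepsilon\int_0^te^{i\varepsilon\omega s}\,\mathbf 1_{t-s<\tau_N}\sum_xG_s(x)\,u_x(t-s)\,ds.$$

With integrals over that subinterval, define

$$\|G\|_1=\int\|G_s\|\,ds,\qquad\|G\|_*=\sup_s\|G_s\|+\int\|\partial_sG_s\|\,ds+\Big(\int\|G_s\|_2^2\,ds\Big)^{1/2}.$$

**Lemma 6.1** *Let $\Psi$ be any polynomial, and let $\Pi_{<2}u=0$. Then w.o.p.*

$$|\mathcal J(G,(\mathcal L_N-i\varepsilon\omega)\Psi)|\lesssim\varepsilon\|G\|_*\,|\!|\!|\Psi|\!|\!|,\tag{6.1}$$

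$$|\mathcal J(G,u)|\le N^{C\theta}\|u\|\big(\varepsilon\|G\|_*+\varepsilon^2\|G\|_1\big),\tag{6.2}$$

$$|\mathcal J(G,F)|\le N^{C\theta}\big(\varepsilon\|G\|_*+\varepsilon^2\|G\|_1+\varepsilon\|\nabla^2G\|_1\big).\tag{6.3}$$

*The last bound also holds for $F+i\varepsilon\nu_N\zeta_0$.*

*Proof.* Apply Dynkin's formula to $s\mapsto e^{i\varepsilon\omega(t-s)}\sum_xG_{t-s}(x)\Psi_x(s)$, stopped at $\tau_N$. The boundary terms, the term with $\partial_sG$ and the jumps are bounded by $2\|G\|_*|\Psi|_{\rm g}$. The set of good configurations is translation invariant. By Young's inequality, the bracket of the martingale is therefore at most $C[\Psi]^2\int\|G_s\|_2^2ds$. Freedman's inequality gives (6.1).

For (6.2), use (5.1) and $\mathcal D=\mathcal L_N-i\varepsilon\omega-\varepsilon^2\mu_N\tilde{\mathcal R}$. By Lemma 4.2, on good configurations

$$u=-(\mathcal L_N-i\varepsilon\omega)\Psi+O(\varepsilon N^{C\theta}\|u\|).$$

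For (6.3), apply (6.2) to $U$ and sum by parts in $B$. The remaining terms of $F$ are bounded by $C\varepsilon N^{6\theta}$. □

In the next two proofs it suffices to work at lattice points and at times in $N^{-10}\mathbb Z$, and to take a union bound. Indeed, w.o.p. no interval of this grid contains more than $N^{\delta/4}$ transitions. These change $\vartheta_r*\zeta$ by $O(N^{\delta/4}r^{-2})$, and $\mathsf A_N$ and $Z_N$ by $O(N^{\delta/4-1/2})$. Between transitions and before $\tau_N$, all terms are $O(N^2)$-Lipschitz in microscopic time.

### 6.2 Propagation of the a priori bounds

**Proposition 6.2** *W.o.p. the configuration $\eta(\tau_N)$ is good.*

*Proof.* Let $t<\tau_N$ be a grid time, and let $r\le\sqrt N$. Apply (2.3) with $t'=(t-t_1)_+$, taking for $\phi$ a translate of $\vartheta_r$ carried by one species. We bound the three terms.

For the drift use (6.3), with $G_s$ a component of $e^{-i\varepsilon\omega s}\phi_s$ on $[0,t-t']$. Lemma 4.1(a) gives $\|G\|_*\le N^{C\theta}$, $\|G\|_1\le Ct_1$ and $\|\nabla^2G\|_1\le C\log N$. So the drift is at most $N^{-1+C\theta}$.

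By (2.4), the martingale has bracket at most $Cr^{-2}\log N$. Its jumps are at most $Cr^{-2}$. So it is at most $N^{\delta/2}/r$ w.o.p.

If $t'=0$, the first term is at most $C\|\vartheta_r*\zeta(0)\|_\infty\le N^{\delta/2}/r$. If $t'>0$, Lemmas 4.1(c) and 4.2 bound it by

$$C\|a(t')\|_\infty+N^{-1/2}\le CN^{\delta/2}/r.$$

Thus $\|\vartheta_r*\zeta(t)\|_\infty\le CN^{\delta/2}/r$. The remark on the grid extends this to time $\tau_N$. □

### 6.3 A closed equation for the amplitude

**Proposition 6.3** *W.o.p., for all $t<\varepsilon^2\tau_N$,*

$$\mathsf A_N(t)=P_t\mathsf A_N(0)+\int_0^tP_{t-s}\big[\mu\lambda_N\mathsf A_N+\beta_N(|\mathsf A_N|^2-2\mathfrak c_N)\mathsf A_N\big](s)\,ds+Z_N(t)+E_N(t),$$

*where $\|E_N(t)\|_\infty\le N^{-\theta/3}$ and $\|Z_N(t)\|_\infty\le N^{\delta/3}$.*

*Proof.* The bound on $Z_N$ follows from Freedman's inequality, since the integral (2.6) has bracket $O(\log N)$.

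We work in microscopic variables, where errors $\lesssim N^{-1/2-\theta/2}$ are acceptable. Apply (2.3) with $t'=0$ and $\phi$ a translate of $\varphi$, and suppress the translation. By Lemma 4.1(b),

$$\phi_s=e^{i\Omega s}g_s\mathbf l+e^{i\varepsilon^2\nu_Ns}\mathcal E_s.$$

**Step I: the terms with $\mathcal E$.** The initial term is $\lesssim N^{-1/2-\theta}$ by Lemma 4.2. The martingale obeys the same bound, by (2.4) and Freedman's inequality. The drift is at most $N^{-1+C\theta}$ by (6.3), because the test function satisfies $\|G\|_1\lesssim N$ and $\|G\|_*+\|\nabla^2G\|_1\lesssim1$.

**Step II: the initial term and the noise.** The remaining initial term rescales to $P_t\mathsf A_N(0)$. The remaining martingale differs from

$$\sum_x\int_0^te^{i\Omega(t-s)}g_{t-s}(x)\,d\mathcal M_x(s)$$

by a martingale whose jumps are bounded by nearby values of $C|\nabla g_{t-s}|$. Its bracket is $O(R^{-2})$, so it is $\lesssim R^{-1}=N^{-1/2-\theta/2}$. The displayed sum rescales to $Z_N$.

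**Step III: the non-linear drift.** It remains to treat $\mathcal J(G,\mathbf lF)$ with $G_s=e^{i\varepsilon^2\nu_Ns}g_s$. Here

$$\|G\|_*\le N^{C\theta},\qquad\|G\|_1\le CN^2,\qquad\|\nabla G\|_1\le CN,\qquad\|\nabla^2G\|_1\le C\log N.$$

By (5.4),

$$\mathbf lF=\beta_N\mathcal W+\ell'-(\mathcal L_N-i\varepsilon\omega)\Psi+\varepsilon\mu_N\Pi_{\ge2}\tilde u+\mathbf lB+u^{\rm err},$$

where $\ell'=\ell+\varepsilon\mu_N\Pi_{<2}\tilde u-i\varepsilon\nu_N\mathbf l\zeta_0$. The third, fourth and fifth terms contribute at most $N^{-1+C\theta}$, by (6.1), (6.2) and summation by parts respectively. The last term contributes at most $CN^{-1/2-\theta}$. By (5.3), replacing $\mathcal W$ by $|a|^2a$ costs $\lesssim N^{-1/2-\theta}$.

After rescaling we obtain the cubic term of the statement, with an additional multiplier $\hat\vartheta(\varepsilon R\,\cdot)$. Removing this multiplier changes $P_s$ by an operator of norm at most $C\min(1,\varepsilon^2R^2/s)$ on $L^\infty$. The resulting error in $\mathsf A_N$ is $\lesssim\varepsilon^2R^2$.

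**Step IV: the affine drift.** The polynomial $\ell'$ has norm at most $\varepsilon N^{C\theta}$ and range $N^{1/2+C\theta}$. We claim that

$$\mathcal J(G,\ell')=(\operatorname{res}\ell')\,\mathcal J(G,\mathbf l\zeta_0)+O(N^{-1+C\theta}).\tag{6.4}$$

The constant term of $\ell'$ fits into the error, since $\sum_xg_s(x)=1$ and $|\int_0^te^{i\Omega s}ds|\le CN$. In the linear part we replace each $\zeta_x$ by $\zeta_0$. By summation by parts and Lemma 4.2, this costs at most

$$\varepsilon\,\|\ell'\|\cdot N^{1/2+C\theta}\cdot\|\nabla G\|_1\cdot N^{-1/2+\delta}\le N^{-1+C\theta}.$$

We are left with $(\operatorname{res}\ell')\,\mathbf l\zeta_0+\varepsilon y\zeta_0$, where $y\mathbf r=0$ and $|y|\le N^{C\theta}$. As $i\omega$ is a simple eigenvalue, $y=y'(J-i\omega)$ with $|y'|\le C|y|$. Therefore

$$\varepsilon y\zeta_0=(\mathcal L_N-i\varepsilon\omega)(y'\zeta_0)-y'D\Delta\zeta_0-\varepsilon y'(F+i\varepsilon\nu_N\zeta_0).$$

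These three terms contribute at most $N^{-1+C\theta}$, by (6.1), summation by parts and (6.3) respectively. This proves (6.4).

By (5.5), $N\operatorname{res}\ell'=\mu\lambda_N-2\beta_N\mathfrak c_N$. So the main term of (6.4) rescales to the linear terms of the statement. □

## 7 Lift of the martingales to Wick powers

### 7.1 Properties of the brackets

**Lemma 7.1** *Let $u$ be a local function with bounded support and bounded coefficients. Let $H$ be a test function as in Section 6.1, with each $H_s$ being $\sqrt N$-smooth, $\|H\|_1\lesssim1$ and $\|H\|_*\lesssim\varepsilon$. Then w.o.p.*

$$\Big|\int_0^t\mathbf 1_{t-s<\tau_N}\sum_xH_s(x)\big(u_x(t-s)-\mathbf E_{\rho_*}u\big)\,ds\Big|\le N^{-1/3}.$$

*Proof.* The part of degree one is $\lesssim N^{-1/2}$ by Lemma 4.2. The rest equals $N\mathcal J(e^{-i\varepsilon\omega s}H,\Pi_{\ge2}u)$, which is at most $N^{-1+C\theta}$ by (6.2). □

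The brackets $\langle\mathcal M_x,\bar{\mathcal M}_x\rangle$ and $\langle\mathcal M_x,\mathcal M_x\rangle$ grow at rate $\varepsilon$ times local functions. The first of these functions has mean $\Gamma+O(N^{-1+6\theta})$. Apply Lemma 7.1 with $H_s=|g_s|^2$ and $H_s=e^{2i\Omega s}g_s^2$. The function $s\mapsto\sum_xg_s(x)^2$ has supremum and total variation $O(R^{-2})$. Its integral against $e^{2i\Omega s}$ over any interval is therefore $O(N/R^2)=O(N^{-\theta})$.

For $s\le t\le T$ and a unit complex number $\mathsf e$, define

$$V_1(s,X)=\operatorname{Re}\big(\mathsf e\,P_{t-s}Z_N(s)(X)\big),\qquad\mathfrak c_N(s,t)=\Gamma\int_0^s\|\mathsf g_{t-s'}\|_{L^2}^2ds'.$$

For fixed $t$ and $X$, the process $V_1$ is a martingale in $s$. The preceding estimates, and the definition of $\mathsf M$ after $\tau_N$, give

$$\langle V_1(\cdot,X)\rangle_s=\tfrac12\mathfrak c_N(s,t)+O(N^{-\theta})\qquad\text{w.o.p.}\tag{7.1}$$

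**Lemma 7.2** *$Z_N\to Z$ in law in $\mathcal D([0,T],H^{-3})$.*

*Proof.* For $p\in2\pi\mathbb Z^2$ let $\hat{\mathsf M}_p=\sum_xe^{-ip\cdot x/N}\mathsf M_x$. Apply Lemma 7.1 to $H_s(x)=N^{-4}e^{ip\cdot x/N}$, with and without the factor $e^{2i\Omega s}$. In probability,

$$\langle\hat{\mathsf M}_p,\overline{\hat{\mathsf M}_{p'}}\rangle_t\to\Gamma t\,\mathbf 1_{p=p'},\qquad\langle\hat{\mathsf M}_p,\hat{\mathsf M}_{p'}\rangle_t\to0.$$

The jumps vanish uniformly, so the $\hat{\mathsf M}_p$ converge jointly to independent complex Brownian motions. The $p$-th Fourier coefficient of $Z_N$ is

$$\hat\vartheta(\varepsilon Rp)\int_0^te^{-(t-s)d|p|^2}d\hat{\mathsf M}_p(s).$$

By integration by parts, it depends continuously on $\hat{\mathsf M}_p$ and is bounded by $C\sup|\hat{\mathsf M}_p|$. Doob's inequality bounds the second moment of this supremum uniformly in $p$ and $N$. This controls the high modes in $H^{-3}$. □

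### 7.2 Moment bounds

We represent Wick powers by iterated integrals, as in [MW17].

**Proposition 7.3** *The pair $(Z_N,\mathbf Y(Z_N,\mathfrak c_N))$ converges in law to $(Z,\mathbf Y_\infty)$ in $\mathcal D([0,T],H^{-3})\times\mathcal Y$.*

*Proof.* In this proof $q$ may be any exponent at least $1000$. Fix $t$ and $\mathsf e$. For $n=2,3$ let

$$V_n(s,X)=n\int_0^sV_{n-1}(s'-,X)\,dV_1(s',X).$$

Put $\mathfrak l(s)=1+\log\frac{T+1}{s+\varepsilon^2R^2}$. Lemma 4.1(a) gives $\langle V_1\rangle_s\le C\mathfrak l(t-s)$, and the jumps of $V_1$ are $O(N^{-1/2})$. By the BDG inequality and induction,

$$\Big\|\sup_{s'\le s}|V_n(s',X)|\Big\|_{L^q}\le C\,\mathfrak l(t-s)^{n/2}.\tag{7.2}$$

**Step I: Hermite polynomials.** Itô's formula gives

$$V_2=V_1^2-[V_1],\qquad V_3=V_1^3-3[V_1]V_1+2\sum(\Delta V_1)^3,$$

where $[V_1]$ now denotes the quadratic variation. The martingale $[V_1]-\langle V_1\rangle$ has jumps $O(N^{-1})$ and bracket $O(N^{-1}\log N)$. Also $\sum|\Delta V_1|^3\le CN^{-1/2}[V_1]$.

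Let $\mathsf H_1(x,c)=x$, $\mathsf H_2(x,c)=x^2-c$ and $\mathsf H_3(x,c)=x^3-3cx$, and put

$$\tilde V_n(s,X)=\mathsf H_n\big(V_1(s,X),\tfrac12\mathfrak c_N(s,t)\big).$$

By (7.1) and (7.2), $\|V_n(s,X)-\tilde V_n(s,X)\|_{L^q}\le N^{-\theta/2}$, uniformly in $s,t,X$. Since $L^q(\mathbb T)\subset\mathcal C^{-\alpha}$, the $q$-th moment of the $\mathcal C^{-\alpha}$ norm of this difference tends to zero uniformly.

**Step II: the recent noise.** Let $0<h,\varrho\le1$, and let $\psi$ satisfy $\|\psi\|_{L^1}\le1$ and $\|\psi\|_\infty\le\varrho^{-2}$. Lemma 4.1(a) gives

$$N^{-2}\sum_x(|\psi|*|\mathsf g_s|)^2(x/N)\le C(\varrho^2+s)^{-1}.$$

Apply the BDG inequality to the martingale $\int\psi(X)V_n(s,X)\,dX$, followed by Minkowski's inequality and (7.2). With $t_h=(t-h)_+$ and $n\le3$, this gives

$$\Big\|\int\psi\,\big(V_n(t)-V_n(t_h)\big)\Big\|_{L^q}^2\le C\int_0^{h\wedge t}\frac{\mathfrak l(s)^2}{\varrho^2+s}ds+\frac{C\log^2N}N\le C\varrho^{-\alpha}\big(h^{\alpha/4}+N^{-1/2}\big).$$

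Take for $\psi$ multiples of the Littlewood–Paley kernels, and use the embedding $B_{q,q}^{-3\alpha/4}\subset\mathcal C^{-\alpha}$. Together with Step I, this yields

$$\limsup_{N\to\infty}\ \sup_{t\le T}\ \mathbb E\,\|\tilde V_n(t)-\tilde V_n(t_h)\|_{\mathcal C^{-\alpha}}^q\le Ch^{\alpha q/8}.\tag{7.3}$$

**Step III: the limit.** For fixed $h$, the process $t\mapsto\tilde V_n(t_h)$ vanishes for $t\le h$. For $t>h$ it is a polynomial in $P_hZ_N(t-h)$, its conjugate, and the uniformly convergent function $\mathfrak c_N(t-h,t)$. By Lemma 7.2 it converges in law, jointly with $Z_N$ and jointly in $n$ and finitely many $\mathsf e$.

The components of $\mathbf Y(Z_N(t),\mathfrak c_N(t,t))$ are multiples of Fourier coefficients of $\tilde V_n(t)$ in the angle of $\mathsf e$. They are therefore fixed linear combinations of its values at the seventh roots of unity. Moreover, $\mathfrak c_N-\mathfrak c_N(t,t)$ converges for $t>0$ and is bounded by $C(1+|\log t|)$. Using (7.3) with exponent $2q$, we conclude that $\mathbf Y(Z_N,\mathfrak c_N)$ is approximated in $\mathcal Y$, as $h\to0$ and asymptotically uniformly in $N$, by processes that converge in law.

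All of this remains true if $\tau_N$ is replaced by $0$, and the limits for fixed $h$ are the same. In that case $Z_N$ has the law of $Z^{(R/N)}$, and the limit is $(Z,\mathbf Y_\infty)$ by definition. The original sequence therefore has the same limit. □

## 8 Proof of the main convergence result

Choose $\mu_N^c$ and $\nu_N$ by (5.5). By (1.6), the functions $\mathsf A_N(0)$ are bounded in $\mathcal C^{-\alpha/2}$. Their Fourier coefficients converge to those of $A_0$. By compact embedding, $\mathsf A_N(0)\to A_0$ in $\mathcal C^{-\alpha}$.

Set $E_N(t)=0$ for $t\ge\varepsilon^2\tau_N$, and also outside the event of Proposition 6.3. Let $\mathbf Y_N=\mathbf Y(Z_N+E_N,\mathfrak c_N)$. This differs from $\mathbf Y(Z_N,\mathfrak c_N)$ by $O(N^{\delta-\theta/3})$ in the supremum norm. So Proposition 7.3 gives $(Z_N,\mathbf Y_N)\to(Z,\mathbf Y_\infty)$ in law.

By Skorokhod's theorem we may assume that this convergence is almost sure. We then sample the particle system and the $\mathsf B_x$ from their conditional law given $(Z_N,\mathbf Y_N)$. Since $Z$ is continuous, $Z_N\to Z$ uniformly in $H^{-3}$.

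Let $v_N$ be the maximal solution of (3.1) with data $(\mathsf A_N(0),\mathbf Y_N,\mu\lambda_N,\beta_N)$. By Proposition 6.3 and uniqueness, w.o.p.

$$\mathsf A_N=Z_N+E_N+v_N\qquad\text{on }[0,\varepsilon^2\tau_N).\tag{8.1}$$

Now work on the event $\{T<T_*\}$. By Lemma 5.4 and Proposition 3.1, $v_N$ exists on $[0,T]$ for large $N$, and

$$v_N-P_\bullet\mathsf A_N(0)\longrightarrow v-P_\bullet A_0\qquad\text{in }C([0,T],\mathcal C^{2\alpha}).\tag{8.2}$$

We have $\|P_t\mathsf A_N(0)\|_\infty\le CN^{\delta/4}$, and $\|Z_N\|_\infty\le N^{\delta/3}$ before $\tau_N$. Outside an event of vanishing probability, (8.1) and (8.2) therefore give $\|\mathsf A_N\|_\infty\le2N^{\delta/3}$ before time $\varepsilon^2\tau_N$. One more transition cannot raise this above $N^{\delta/2}$. Also $\eta(\tau_N)$ is good, by Proposition 6.2. Hence $\tau_N=TN^2$.

Almost surely there is no transition at time $TN^2$. So (8.1) and (8.2) show that

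$$\mathbf 1_{T<T_*}\sup_{t\le T}\|\mathsf A_N(t)-A(t)\|_{H^{-3}}\to0\qquad\text{in probability.}$$

It remains to remove the smoothing. The Fourier coefficients of $A_N$ and $\mathsf A_N$ agree for $|p|\le N/R$, and all of them are $O(N^{1/2})$. Therefore

$$\sup_t\|A_N(t)-\mathsf A_N(t)\|_{H^{-3}}\le CN^{1/2}(R/N)^2=CN^{\theta-1/2}.$$

This proves Theorem 1.1. □
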